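# Non-trivial functional equations for the 8-logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gangl found functional equations for the polylogarithm in weights up to 7. In higher weight only the inversion and distribution relations have been known. We construct non-trivial functional equations in weight 8, one for each pair of coprime integers $r>s\ge1$. The smallest has 157 terms, with arguments in $\mathbb Q(i)(t)$. We also construct an infinite family of two-variable equations in weight 7. All proofs can be checked by hand.

## 1. Introduction

Define $\beta_k$ by $2x/(e^{2x}-1)=\sum\beta_kx^k$. For $n\ge2$, Zagier's single-valued polylogarithm [Z] is
$$\mathcal L_n(z)=\Re_n\sum_{k=0}^{n-1}\beta_k\log^k|z|\,\mathrm{Li}_{n-k}(z),$$
where $\Re_n$ is the real part for odd $n$ and the imaginary part for even $n$. It is continuous on $\mathbb P^1(\mathbb C)$, vanishes at $0$ and $\infty$, and satisfies $\mathcal L_n(\bar z)=(-1)^{n-1}\mathcal L_n(z)$. We extend it linearly to formal sums.

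A *functional equation of weight $n$* is a finite sum $\xi=\sum c_f[f]$ of algebraic functions, with $c_f\in\mathbb Q$, such that $\mathcal L_n(\xi)$ is constant. It is *trivial* if it is a linear combination of constant terms and of the inversion and distribution relations
$$[f]+(-1)^n[1/f],\qquad [f^m]-m^{n-1}\sum_{\zeta^m=1}[\zeta f],$$
where $f$ may be any algebraic function.

### Previous results

Kummer [K] found non-trivial equations for $n\le5$. Gangl [G1] obtained a family in weight 6 and a computer-verified equation of weight 7, with two variables and 274 terms. He gave further equations up to weight 7 in [G2].

Charlton, Gangl and Radchenko [CGR, §1] record that for $n>7$ only the inversion and distribution relations are known. I know of no later improvement.

### New results

We use twelve functions $u_j=\pm w^{a_j}(1-w)^{b_j}$.

| $j$ | $u_j$ | $(a_j,b_j)$ | $j$ | $u_j$ | $(a_j,b_j)$ |
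|---|---|---|---|---|---|
| 1 | $w$ | $(1,0)$ | 7 | $w(1-w)^2$ | $(1,2)$ |
| 2 | $1-w$ | $(0,1)$ | 8 | $w^2(1-w)$ | $(2,1)$ |
| 3 | $w/(w-1)$ | $(1,-1)$ | 9 | $(1-w)^2/w^3$ | $(-3,2)$ |
| 4 | $w(1-w)$ | $(1,1)$ | 10 | $w^2/(1-w)^3$ | $(2,-3)$ |
| 5 | $(w-1)/w^2$ | $(-2,1)$ | 11 | $w/(w-1)^3$ | $(1,-3)$ |
| 6 | $-w/(1-w)^2$ | $(1,-2)$ | 12 | $(w-1)/w^3$ | $(-3,1)$ |

With $i=\sqrt{-1}$, put
$$\begin{aligned}
P(u)&=180[u]-900[-u]+150\big([2u]+[\tfrac u2]\big)+\sum_\pm\Big(360[\pm iu]-480[(1\pm i)u]-480\big[\tfrac{1\pm i}2u\big]\Big),\\
Q(u)&=-2[4u]+10[2u]-25[-\tfrac u2]-32\sum_\pm\big[\tfrac{1\pm i}2u\big],\\
R(u)&=3[\tfrac u2].
\end{aligned}$$

**Theorem 1.** *Let*
$$\begin{aligned}\eta(w)={}&P(u_1)-\tfrac12P(u_2)+\tfrac13P(u_3)-Q(u_4)-\tfrac14Q(u_5)+\tfrac15Q(u_6)\\&-\tfrac13R(u_7)-\tfrac17R(u_9)+\tfrac18R(u_{10})+\tfrac17R(u_{11})-\tfrac15R(u_{12}).\end{aligned}$$
*For $t\in\mathbb C$ with $D=t^2-t+1\neq0$, put $T=t^2(1-t)^2/D^3$. Then $\mathcal L_8$ vanishes on*
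$$\begin{aligned}&\eta\Big(\frac tD\Big)+\eta\Big(\frac{1-t}D\Big)+\eta\Big(\frac{t(t-1)}D\Big)-\frac{21}5\Big[\frac T2\Big]-\frac57\Big[-\frac T4\Big]-\frac{15}{56}[8T]\\&\qquad-\frac87\sum_\pm\Big[-\frac{1\pm i}2T\Big]+\frac{24}{35}\sum_\pm\big[2(1\pm i)T\big].\end{aligned}$$
*This functional equation of weight 8 is non-trivial.*

This is the first member of an infinite family. Write $F_j=P(u_j)$ for $j\le3$, $F_j=Q(u_j)$ for $4\le j\le6$, and $F_j=R(u_j)$ for $j\ge7$. Let $Y$ be the set of nine points $q$ in the next table. For each of them the table gives a pair of indices and a constant $C_q$. Let $J(q)$ consist of $1,\dots,6$ and that pair.

| $q$ | $-1$ | $2$ | $\frac12$ | $\pm i$ | $1\pm i$ | $\frac{1\pm i}2$ |
|---|---|---|---|---|---|---|
| pair | 8, 12 | 7, 11 | 9, 10 | 7, 9 | 8, 10 | 11, 12 |
| $C_q$ | 1800 | 1800 | 1800 | −2880 | −2880 | −2880 |

**Theorem 2.** *Let $r>s\ge1$ be coprime, with $(r,s)\ne(2,1)$. Put $\varphi(w)=w^r(1-w)^s$ and $\Delta_j=sa_j-rb_j$. For $T\in\mathbb C$, let $w_1,\dots,w_{r+s}$ be the roots of $\varphi(w)=T$. Then*
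$$\sum_{k=1}^{r+s}\sum_{j=1}^{12}\frac{\mathcal L_8\big(F_j(w_k)\big)}{\Delta_j}=\sum_{q\in Y}\frac{C_q}{\prod_{j\in J(q)}\Delta_j}\;\mathcal L_8\Big(\frac T{\varphi(q)}\Big).$$
*Each of these functional equations is non-trivial.*

Theorem 3, in §6, gives an infinite family of genuinely two-variable equations in weight 7. Our equations of weight 8 have one variable. We do not obtain a two-variable equation in weight 8, or any equation in weight 9.

### Method

We first find an equation of weight 7 whose arguments all have the form $\kappa w^a(1-w)^b$ (§3). It rests on the factorisation
$$w(1-w)^2-2=(w-2)(w^2+1).$$
We then raise its weight by dividing each coefficient by $sa-rb$ and summing over the roots of $w^r(1-w)^s=T$ (§4).

Sums over the roots of such equations, and the use of $S_3$-symmetric sets of monomials in $w$ and $1-w$, come from Gangl's work [G1, G2].

## 2. A criterion

Let $X$ be a compact connected Riemann surface. Let $V=(\mathbb C(X)^\times/\mathbb C^\times)\otimes\mathbb Q$, written additively, and let $\langle f\rangle\in V$ be the class of $f$. The space $V$ injects into the corresponding space of any finite cover of $X$.

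We regard $\operatorname{Sym}V\otimes\bigwedge V$ as the algebra of polynomial differential forms in the elements of $V$. For non-constant $f$ put
$$\omega_n[f]=\langle f\rangle^{n-2}\,d\langle f\rangle\wedge d\langle1-f\rangle .$$
Put $\omega_n[f]=0$ for constant $f$, and extend linearly. These forms are closed.

**Proposition 1.** *If $n\ge2$ and $\omega_n(\xi)=0$, then $\mathcal L_n(\xi)$ is constant on $X$.*

For $X=\mathbb P^1$, which suffices for Theorem 1, this is Zagier's criterion [Z] as sharpened by Rudenko [R]. We adapt their arguments to arbitrary $X$.

*Proof.* We may assume that $\xi=\sum c_f[f]$ has no constant terms. Put $W=\mathbb C(X)^\times\otimes\mathbb Q$ and $W_0=\mathbb C^\times\otimes\mathbb Q$, and choose a splitting $W=W_0\oplus V$. Let $\Omega$ be the closed form defined like $\omega_n(\xi)$, but using classes in $W$.

*Step 1: $\Omega$ lies in $\operatorname{Sym}W_0\otimes\bigwedge^2W_0$.*

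Let $M\subset\bigwedge^2W$ be the common kernel of the tame symbols $\bigwedge^2W\to W_0$ at all points of $X$. It contains every $f\wedge(1-f)$, so $\Omega\in\operatorname{Sym}W\otimes M$.

An element of $M$ with zero $\bigwedge^2V$-component lies in $\bigwedge^2W_0$. Indeed, write its mixed component as $\sum\kappa_a\wedge g_a$, with $g_a\in V$ and linearly independent $\kappa_a\in W_0$. The tame symbols give $\operatorname{ord}_xg_a=0$ for all $x$, so $g_a=0$.

Write $\Omega=\sum_j(\Omega_j^{VV}+\Omega_j^{0V}+\Omega_j^{00})$. The superscript gives the type of the two differentials, and $j$ is the degree of the coefficient in the $W_0$-variables. Similarly write $d=d_0+d_V$.

By hypothesis $\Omega_0^{VV}=0$. If $\Omega_j^{VV}=0$, then $\Omega_j^{0V}=0$ by the property of $M$ just proved. Closedness gives
$$d_0\Omega^{VV}_{j+1}=-d_V\Omega_j^{0V}=0.$$
Since $j+1>0$, this forces $\Omega_{j+1}^{VV}=0$. By induction only the $\Omega_j^{00}$ survive. Closedness now gives $d_V\Omega=0$, which completes Step 1.

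*Step 2: induction on $n$.*

Put $\nu=\log|z|$ and $\theta=\arg z$. We have $d\mathcal L_2=\nu\,d\arg(1-z)-\log|1-z|\,d\theta$, so Step 1 settles $n=2$. For $n\ge3$ we use the standard formula
$$d\mathcal L_n=(-1)^n\mathcal L_{n-1}\,d\theta-\sum_{k=2}^{n-2}\beta_k\nu^{k-1}\mathcal L_{n-k}\,d\nu+\beta_{n-1}\nu^{n-2}\big(\log|1-z|\,d\nu-\nu\,d\log|1-z|\big).$$
It follows by differentiating the generating series $\frac{2\nu v}{e^{2\nu v}-1}\sum_{m\ge1}\mathrm{Li}_m(z)v^{m-1}$.

Apply this formula to $\xi$. The contribution of the last term is a linear image of $\Omega$, and it vanishes by Step 1.

For the other terms, take a finite-dimensional subspace of $W$ containing the arguments of $\xi$, with a basis $g_a$ adapted to $W_0\oplus V$. Let $\lambda_a$ be the dual basis. After expansion, every term is a multiple of $d\log|g_a|$ or $d\arg g_a$, with a factor
$$\mathcal L_{n-k}\Big(\sum c_f\,\lambda_a(f)\lambda_{a_2}(f)\cdots\lambda_{a_k}(f)[f]\Big),\qquad1\le k\le n-2.$$
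If $g_a\in W_0$, the differential is zero. Otherwise $\lambda_a$ kills constants, so it is a linear combination of valuations $\operatorname{ord}_x$. It therefore suffices to show that $\mathcal L_{n-k}(\xi')=0$ for
$$\xi'=\sum c_f\operatorname{ord}_x(f)\lambda_{a_2}(f)\cdots\lambda_{a_k}(f)[f].$$

Up to a non-zero factor, the weight $n-k$ form of $\xi'$ over $W$ is obtained by differentiating the coefficients of $\Omega$ $k$ times. So $\omega_{n-k}(\xi')=0$ by Step 1, and $\mathcal L_{n-k}(\xi')$ is constant by induction. At $x$ every argument of $\xi'$ is $0$ or $\infty$, so the constant is zero. ∎

## 3. An equation of weight 7

In the space $V$ attached to $\mathbb C(w)$, put
$$A=\langle w\rangle,\qquad B=\langle1-w\rangle,\qquad Z_q=\langle w-q\rangle,\qquad \ell_j=a_jA+b_jB.$$
Let $f=\kappa w^a(1-w)^b$ be non-constant, with $f(0)\ne1$ and $f(1)\ne1$, and put $\ell=aA+bB$. Then
$$\langle1-f\rangle=\sum_{f(q)=1}Z_q+\min(a,0)A+\min(b,0)B,$$
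where $q$ runs over the finite solutions, with multiplicity. Hence
$$\omega_n[f]=\frac1{n-1}\sum_{f(q)=1}d(\ell^{n-1})\wedge dZ_q+h(f)\,\ell^{n-2}\,dA\wedge dB,\tag{1}$$
with $h(f)=a\min(b,0)-b\min(a,0)$. Formula (1) also holds for $f=w$ and $f=1-w$, if we omit the sum and put $h(w)=1$ and $h(1-w)=-1$.

Let $\mathfrak S\cong S_3$ be the group of Möbius maps permuting $0,1,\infty$. It preserves $Y$. The functions $u_4,u_5,u_6$ form one $\mathfrak S$-orbit, and $u_7,\dots,u_{12}$ form another.

For every argument $f$ of every $F_j$, the points $q$ in (1) lie in $Y$. For $j\le3$ this is immediate. For $j\ge4$ it follows by symmetry from these solution sets:

| equation | $u_4=\frac14$ | $u_4=\frac12$ | $u_4=-2$ | $u_4=1\pm i$ | $u_7=2$ |
|---|---|---|---|---|---|
| solutions | $\frac12,\frac12$ | $\frac{1+i}2,\frac{1-i}2$ | $-1,2$ | $\pm i,\ 1\mp i$ | $2,i,-i$ |

Let $c_j(q)$ be the coefficient of the term of $F_j$ whose argument equals 1 at $q$, times the multiplicity of $q$. If there is no such term, put $c_j(q)=0$. For $j\ge7$ we get $c_j(q)=3$ when $j\in J(q)$, and $0$ otherwise. The remaining values are:

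| $q$ | $c_1$ | $c_2$ | $c_3$ | $c_4$ | $c_5$ | $c_6$ |
|---|---|---|---|---|---|---|
| $-1$ | −900 | 150 | 150 | −25 | −25 | −4 |
| $2$ | 150 | −900 | 150 | −25 | −4 | −25 |
| $1/2$ | 150 | 150 | −900 | −4 | −25 | −25 |
| $\pm i$ | 360 | −480 | −480 | −32 | −32 | 10 |
| $1\pm i$ | −480 | 360 | −480 | −32 | 10 | −32 |
| $(1\pm i)/2$ | −480 | −480 | 360 | 10 | −32 | −32 |

By (1),
$$\omega_7\Big(\sum_jF_j\Big)=\frac16\sum_{q\in Y}dG_q\wedge dZ_q+H\,dA\wedge dB,\qquad G_q=\sum_jc_j(q)\ell_j^6,$$
where $H\in\mathbb Q[A,B]$ is homogeneous of degree 5.

**Proposition 2.** *We have $G_q=0$ for all $q\in Y$, and $H=0$.*

*Proof.* The group $\mathfrak S$ permutes $u_1^{\pm1},u_2^{\pm1},u_3^{\pm1}$, and the coefficient of $[\kappa u]$ in $P(u)$ is unchanged by $\kappa\mapsto1/\kappa$. Together with the orbit statements above, this shows that $\mathfrak S$ permutes the $G_q$. So it suffices to treat $q=-1$ and $q=i$.

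Put $y=A-2B=\ell_6$. Up to sign,
$$2\ell_2,\,2\ell_3=y\mp A,\qquad \ell_7,\,\ell_9=y\mp2A,\qquad2\ell_4,\,2\ell_5=y\mp3A,\qquad2\ell_8,\,2\ell_{12}=y\mp5A.$$
With $S_m=(y+mA)^6+(y-mA)^6$, the table gives
$$\begin{aligned}64\,G_{-1}&=3S_5-25S_3+150S_1-256y^6-57600A^6,\\-2\,G_i&=S_3-6S_2+15S_1-20y^6-720A^6.\end{aligned}$$
For $k=0,2,4,6$, the numbers $3\cdot5^k-25\cdot3^k+150$ are $128,0,0,28800$, and the numbers $3^k-6\cdot2^k+15$ are $10,0,0,360$. So both expressions vanish.

The coefficients of $P$, $Q$ and $R$ sum to $-1620$, $-81$ and $3$ respectively. Therefore (1) gives
$$\begin{aligned}H={}&180(A^5-B^5)+1620(A-B)^5+162\big((2A-B)^5+(A-2B)^5\big)\\&-18\big((3A-2B)^5+(2A-3B)^5\big)-9\big((3A-B)^5+(A-3B)^5\big).\end{aligned}$$
This is antisymmetric in $A$ and $B$. The coefficients of $A^5$, $-5A^4B$ and $10A^3B^2$ are
$$\begin{aligned}180+1620+5346-4950-2196&=0,\\1620+2916-3780-756&=0,\\1620+1944-3240-324&=0.\end{aligned}$$
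Thus $H=0$. ∎

## 4. Raising the weight

Let $r>s\ge1$ be coprime, now allowing $(r,s)=(2,1)$. Put
$$\alpha=\langle\varphi\rangle=rA+sB,\qquad\partial=s\frac\partial{\partial A}-r\frac\partial{\partial B}.$$
Then $\partial\ell_j=\Delta_j$, and the kernel of $\partial$ on $\mathbb Q[A,B]$ is $\mathbb Q[\alpha]$. We have $\Delta_j=0$ only when $(r,s)=(2,1)$ and $j=8$. Define
$$\eta=\sum_{\Delta_j\ne0}F_j/\Delta_j.$$
By (1),
$$\omega_8(\eta)=\frac17\sum_{q\in Y}dE_q\wedge dZ_q+\widetilde H\,dA\wedge dB,\qquad E_q=\sum_{\Delta_j\neq0}\frac{c_j(q)}{\Delta_j}\ell_j^7,\tag{2}$$
with $\widetilde H$ homogeneous of degree 6. The term $F_8$ contributes nothing to $H$, so in every case $\partial\widetilde H=6H=0$. Hence $\widetilde H\,dA\wedge dB$ is a constant multiple of $\alpha^6\,dA\wedge d\alpha$.

Let $X$ be the curve whose function field is the splitting field of $\varphi(w)-T$ over $\mathbb C(T)$, and let $w_k\in\mathbb C(X)$ be the roots. Each substitution $w\mapsto w_k$ sends $\alpha$ to $\langle T\rangle$. Evaluating $\varphi(w)-T=\pm\prod_k(w-w_k)$ at $w=0$ and at $w=q$ gives
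$$\sum_k\langle w_k\rangle=\langle T\rangle,\qquad\sum_k\langle w_k-q\rangle=\langle1-T/\varphi(q)\rangle\quad(q\ne0,1).\tag{3}$$
Write $\operatorname{Tr}$ for the operation of substituting $w_k$ and summing over $k$. By (3),
$$\operatorname{Tr}(\alpha^6\,dA\wedge d\alpha)=0,\qquad\operatorname{Tr}(\alpha^{n-2}\,d\alpha\wedge dZ_q)=\omega_n[T/\varphi(q)].\tag{4}$$

### The identity of Theorem 2

Here all $\Delta_j$ are non-zero, so $\partial E_q=7G_q=0$. Thus $E_q=e_q\alpha^7$ for some $e_q\in\mathbb Q$. By (2) and (4), $\omega_8$ kills
$$\Xi=\sum_k\eta(w_k)-\sum_{q\in Y}e_q[T/\varphi(q)].$$
By Proposition 1, $\mathcal L_8(\Xi)$ is constant. For real $T$ the formal sum $\Xi$ is invariant under complex conjugation. Since $\mathcal L_8(\bar z)=-\mathcal L_8(z)$, the constant is zero.

It remains to compute $e_q$. Comparing the coefficients of $B^7$ and of $A^7$ in $E_q=e_q\alpha^7$ gives
$$e_q=s^{-7}\sum_{j\in J(q)}\frac{c_j(q)b_j^7}{\Delta_j}=r^{-7}\sum_{j\in J(q)}\frac{c_j(q)a_j^7}{\Delta_j}.$$
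This computation is valid with $r,s$ as indeterminates. So $e_q$ is a homogeneous rational function of degree $-8$ in $(r,s)$. The two expressions together show that its poles are at most simple and lie on the eight distinct lines $\Delta_j=0$, $j\in J(q)$. Hence $e_q\prod_{j\in J(q)}\Delta_j$ is constant.

Letting $\Delta_2=-r$ tend to zero shows that this constant is
$$c_2(q)\prod_{j\in J(q)\setminus\{2\}}a_j.$$
For the six rows of the table in §3, in order, this equals
$$150\cdot12,\quad(-900)(-2),\quad150\cdot12,\quad(-480)\cdot6,\quad360\cdot(-8),\quad(-480)\cdot6.$$
These are the numbers $C_q$. Therefore
$$e_q=C_q\Big/\prod_{j\in J(q)}\Delta_j,\tag{5}$$
which proves the identity.

### The identity of Theorem 1

Take $(r,s)=(2,1)$. Then
$$(\Delta_1,\dots,\Delta_{12})=(1,-2,3,-1,-4,5,-3,0,-7,8,7,-5),$$
so $\eta$ is the sum in Theorem 1. The functions $t/D$, $(1-t)/D$ and $t(t-1)/D$ have elementary symmetric functions $1,0,-T$. They are therefore the roots of $w^2(1-w)=T$.

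If $8\notin J(q)$, then $E_q=e_q\alpha^7$ and (5) holds as before. The values are:

| $q$ | $2$ | $1/2$ | $\pm i$ | $(1\pm i)/2$ |
|---|---|---|---|---|
| $\varphi(q)$ | $-4$ | $1/8$ | $-1\pm i$ | $(1\pm i)/4$ |
| $e_q$ | $5/7$ | $15/56$ | $8/7$ | $-24/35$ |

The other three points, $-1$ and $1\pm i$, are the roots of $\varphi(q)=2$. For them
$$\partial E_q=7(G_q-3\alpha^6)=-21\alpha^6.$$
Since $\partial A=1$, we get $E_q=e_q\alpha^7-21A\alpha^6$ for some $e_q\in\mathbb Q$. Setting $(A,B)=(0,1)$ gives
$$\begin{aligned}e_{-1}&=-75-50+25+\tfrac{25}4+\tfrac{512}5-\tfrac35=\tfrac{161}{20},\\e_{1\pm i}&=-180+160+32-\tfrac52+\tfrac{4096}5-\tfrac{6561}8=\tfrac{343}{40}.\end{aligned}$$

The three extra terms $-21A\alpha^6$ together contribute $-3\,d(A\alpha^6)\wedge d\langle\varphi-2\rangle$ to (2). By (3), the trace of this form is $-21\,\omega_8[T/2]$. So the total coefficient of $\omega_8[T/2]$ in $\operatorname{Tr}\omega_8(\eta)$ is
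$$\tfrac{161}{20}+2\cdot\tfrac{343}{40}-21=\tfrac{21}5.$$
Thus $\omega_8$ kills the sum in Theorem 1. By Proposition 1, $\mathcal L_8$ is constant on it. Taking $t$ real shows that the constant is zero.

## 5. Non-triviality

Keep the notation of §4. Let $\Pi_k$ be the plane spanned by $\langle w_k\rangle$ and $\langle1-w_k\rangle$. It contains $\langle T\rangle$.

**Lemma 3.** *If $k\ne1$, then $\langle w_1\rangle\notin\Pi_k$.*

*Proof.* Put $N=r+s$. The branch points of $\varphi$ are $\infty$, $\varphi(r/N)$ and $0$. The local monodromies are an $N$-cycle, a transposition, and a permutation of cycle type $(r,s)$.

Label the sheets so that the $N$-cycle is $m\mapsto m+1$ modulo $N$. Its product with the transposition has type $(r,s)$, so the transposition exchanges two labels differing by $r$. Since $\gcd(r,N)=1$, the Galois group is the full symmetric group.

Over $T=0$, exactly $r\ge2$ of the roots equal $0$, and the other $s\ge1$ equal $1$. Hence there are points $x,x'\in X$ with
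$$w_k(x)=w_k(x')=0,\qquad w_1(x)=0,\qquad w_1(x')=1.$$
Suppose that $\langle w_1\rangle=a\langle w_k\rangle+b\langle1-w_k\rangle$. Then $\operatorname{ord}_x$ gives $a>0$, while $\operatorname{ord}_{x'}$ gives $a=0$, a contradiction. ∎

Each inversion or distribution relation of weight 8 is killed by $\omega_8$, and the classes of its arguments lie on a single line $\mathbb Q\langle f\rangle$. So in a trivial equation, the sum of the terms whose classes lie on any given line is killed by $\omega_8$.

Apply this to the line $\mathbb Q\langle w_1\rangle$ and to the equation of Theorem 1 or 2. By Lemma 3, and because only $\ell_1$ is proportional to $A$, the terms on this line are exactly those of $s^{-1}P(w_1)$. But
$$\omega_8(P(w))=A^6\,dA\wedge\Big(180\,dB+\sum_{q\in Y}c_1(q)\,dZ_q\Big)\ne0,$$
since $A$, $B$ and the $Z_q$ are linearly independent. So the equations are non-trivial. This completes the proofs of Theorems 1 and 2. ∎

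## 6. Two-variable equations of weight 7

Take two distinct coprime pairs $r>s\ge1$ and $r'>s'\ge1$. Put
$$\varphi=w^r(1-w)^s,\qquad\psi=w^{r'}(1-w)^{s'},\qquad\alpha=\langle\varphi\rangle,\qquad m_\gamma=\langle\psi\circ\gamma\rangle\quad(\gamma\in\mathfrak S).$$
The eight linear forms in $\Lambda_\gamma=\{\ell_1,\dots,\ell_6,\alpha,m_\gamma\}$ are pairwise non-proportional, as one sees from the orders at $0,1,\infty$. For $\ell\in\Lambda_\gamma$ put
$$\mu_\gamma(\ell)=\operatorname{sgn}(\gamma)\prod_{\ell'\in\Lambda_\gamma\setminus\{\ell\}}\det(\ell,\ell')^{-1},$$
with determinants taken in the basis $A,B$.

For $T,U\in\mathbb C^\times$, let $x_k$ be the roots of $\varphi(x)=T$ and $y_l$ the roots of $\psi(y)=U$. Define
$$\begin{aligned}K(T,U)=\sum_{\gamma\in\mathfrak S}\bigg(&\sum_{j=1}^6\frac{\mu_\gamma(\ell_j)}{\deg u_j}\sum_{k,l}\Big[\frac{u_j(x_k)}{u_j(\gamma^{-1}y_l)}\Big]\\&+\mu_\gamma(m_\gamma)\sum_k\Big[\frac{\psi(\gamma x_k)}U\Big]+\mu_\gamma(\alpha)\sum_l\Big[\frac T{\varphi(\gamma^{-1}y_l)}\Big]\bigg).\end{aligned}$$

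**Theorem 3.** *For all $T,U,T_0,U_0\in\mathbb C^\times$,*
$$\mathcal L_7\big(K(T,U)-K(T,U_0)-K(T_0,U)+K(T_0,U_0)\big)=0.$$
*For fixed $T_0,U_0$, this equation is not a linear combination of functional equations each having all its arguments in a field of transcendence degree at most one over $\mathbb C$. In particular, it is non-trivial.*

*Proof.* Fix $U$. The first two groups of terms in $K$ have the form $\sum_k\Theta_U(x_k)$, where $\Theta_U$ is a formal sum of functions of $w$ to which (1) applies.

For $j\le3$, the only solution of $u_j(w)=u_j(q)$ is $q$. For $j=4,5,6$ the solutions are $q$ and $\sigma_jq$, where $\sigma_j\in\mathfrak S$ is the involution fixing $u_j$. This involution fixes $\ell_j$ and has determinant $-1$ on $\mathbb QA+\mathbb QB$. Hence
$$\det(\ell_j,m_{\gamma\sigma_j})=-\det(\ell_j,m_\gamma),\qquad\text{so}\qquad\mu_{\gamma\sigma_j}(\ell_j)=\mu_\gamma(\ell_j).$$
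Finally, the solutions of $\psi(\gamma w)=U$ are the $\gamma^{-1}y_l$. Formula (1) therefore gives
$$\omega_7(\Theta_U)=\frac16\sum_{\gamma,l}d\Big(\sum_{\ell\in\Lambda_\gamma\setminus\{\alpha\}}\mu_\gamma(\ell)\ell^6\Big)\wedge dZ_{\gamma^{-1}y_l}+H_1\,dA\wedge dB,$$
where $H_1\in\mathbb Q[A,B]$ does not depend on $U$.

Lagrange interpolation for eight pairwise non-proportional binary linear forms gives $\sum_{\ell\in\Lambda_\gamma}\mu_\gamma(\ell)\ell^6=0$. So the inner sum equals $-\mu_\gamma(\alpha)\alpha^6$. By (4), the trace of the first part cancels the contribution of the third group of terms in $K$.

Thus $\omega_7(K(\cdot,U))=\operatorname{Tr}(H_1\,dA\wedge dB)$ is independent of $U$. By Proposition 1, $\mathcal L_7(K(T,U)-K(T,U_0))$ is independent of $T$. This is the asserted identity.

For the last statement, note that each argument has the form $g/h$, with $g$ algebraic over $\mathbb C(T)$ and $h$ algebraic over $\mathbb C(U)$. Suppose that $g/h$ is non-constant and algebraic over $\mathbb C(x_1/y_1)$. Then
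$$\frac{d\log g}{d\log x_1}=\frac{d\log h}{d\log y_1}.$$
The left side depends only on $T$ and the right side only on $U$. So both equal a non-zero constant $c$, which is rational by comparison of residues. Thus $\langle g\rangle=c\langle x_1\rangle$ and $\langle h\rangle=c\langle y_1\rangle$. By Lemma 3, applied to $\varphi$ and to $\psi$, the only such term is $\mu_{\mathrm{id}}(\ell_1)[x_1/y_1]$, and its coefficient is non-zero.

Suppose the equation were a linear combination of one-variable equations. In each of those, either all or none of the non-constant arguments are algebraic over $\mathbb C(x_1/y_1)$. Summing those of the first kind would show that $\mathcal L_7(x_1/y_1)$ is constant, which is false. ∎
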